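# On deformations of generalized Calabi-Yau cones with flux

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study generalized Calabi-Yau structures with Ramond-Ramond flux on cones over compact 5-manifolds. These describe supersymmetric $AdS_5$ solutions of type IIB supergravity. On a holomorphic Poisson cone we reduce the equations to a constraint on a closed 2-form and one scalar equation of fourth order. We then prove an unobstructedness theorem at every Sasaki-Einstein 5-manifold whose cone is Calabi-Yau. Each small polystable deformation of the complex and Poisson structures is realized by an exact smooth solution, and the only obstruction is of moment map type. For the 5-sphere this proves the existence, for small couplings, of the solutions attached to the general Leigh-Strassler deformation of $\mathcal N=4$ Yang-Mills theory.

**Contents**

§0. Introduction
§1. Generalized Calabi-Yau structures with flux
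§2. The transverse equation
§3. Deformations of Sasaki-Einstein structures
§4. The obstruction
§5. Examples

## §0. Introduction

In [Go], Goto proved an analogue of the Bogomolov-Tian-Todorov theorem for generalized Calabi-Yau metrical structures, that is, for compatible pairs of closed pure spinors of equal length. On a compact manifold the underlying metric of such a pair is now known to be Kähler and Ricci-flat (see [AFSU]). So the theorem produces no new metrics.

New geometry appears in the equations of Graña, Minasian, Petrini and Tomasiello [GMPT]. There the first spinor is still closed, so it is a generalized Calabi-Yau structure in Hitchin's sense [Hi]. Only the real part of the second spinor is closed, and its imaginary part determines a flux. Conical solutions over a compact 5-manifold $S$ give supersymmetric backgrounds $AdS_5\times S$, and we call them *generalized Sasaki-Einstein structures*. Sasaki-Einstein metrics are the classical examples. We ask whether their deformations are unobstructed.

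Physics predicts the answer. Leigh and Strassler [LS] found that $\mathcal N=4$ Yang-Mills theory remains conformal when its superpotential is deformed by
$$f=\alpha\,w_1w_2w_3+\beta\,(w_1^3+w_2^3+w_3^3).$$
In general the conformal deformations should form the quotient of the infinitesimal ones by the complexified symmetry group [Ko], [GKSTW].

On the geometric side, Aharony, Kol and Yankielowicz [AKY] solved the equations on $S^5$ to second order and found an obstruction at third order. Lunin and Maldacena [LM] obtained exact solutions for torus-invariant deformations, which on $S^5$ means $\beta=0$. Ashmore, Gabella, Graña, Petrini and Waldram [AGGPW] derived the predicted quotient from moment maps for generalized diffeomorphisms. Ashmore, Petrini, Tasker and Waldram [APTW] used that picture to give a continuity argument for existence. These last two arguments apply finite-dimensional properties of moment maps in infinite dimensions. As far as we know, no analytic existence proof has been given, even on $S^5$.

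We give such a proof. Let $S$ be a compact Sasaki-Einstein 5-manifold whose cone has a parallel holomorphic volume form $\Omega_0$. Let $\mathcal T$ be the space of infinitesimal deformations of the transverse complex structure, and $\mathcal F$ the space of holomorphic functions of weight 3 on the cone. A small element $x=(z,f)$ of $V=\mathcal T\oplus\mathcal F$ determines a closed pure spinor $\Phi_x=\Omega_z+df_z$. Let $K$ be the connected group of Sasakian automorphisms preserving $\Omega_0$, and $G$ its complexification.

**Theorem 3-2.** *There are $\delta>0$ and a real-analytic, $K$-equivariant family of smooth compatible pairs $(\Phi_x,\Psi_{x,B_0})$, for $x\in V$ and $B_0\in H^2(S,\mathbb R)$ of norm less than $\delta$, which is the Sasaki-Einstein structure at the origin. Fix $B_0$, and let $Z$ be the set of $x$ for which the pair is a generalized Sasaki-Einstein structure. Then:*

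1. *Every closed $G$-orbit in $V$ that meets $\{|x|<\delta/2\}$ meets $Z$ in exactly one $K$-orbit.*
2. *No non-closed $G$-orbit meets $Z$.*
3. *The total 5-form flux is constant on $Z$, and the 3-form flux is nonzero wherever $f_z\neq0$.*

Thus $Z/K$ is identified near the origin with $V/\!/G$. When $K$ is trivial, every deformation is unobstructed.

**Theorem 5-1.** *For all sufficiently small $(\alpha,\beta)\in\mathbb C^2$ there is a smooth generalized Sasaki-Einstein structure on $S^5$ whose closed pure spinor is*
$$dw_1\wedge dw_2\wedge dw_3+d\big(\alpha\,w_1w_2w_3+\beta(w_1^3+w_2^3+w_3^3)\big).$$

These results are local in the parameters. We do not treat large deformations, and we do not prove that every nearby supergravity solution is equivalent to a member of our family.

Several ideas come from earlier work. We use Tomasiello's form of the equations [To]. Generalized geometry on the cone, with its contact form and its reduction along the Reeb field, was developed in [GGPSW] and [GS]. The relation between superpotentials and Poisson structures appears in [Wi]. The passage to a finite-dimensional stability problem follows the pattern of Székelyhidi [Sz]. Apostolov, Pym and Streets [APS] treat the corresponding question for a different equation, that of constant scalar curvature generalized Kähler structures.

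The paper is arranged as follows. Section 1 states the equations. Section 2 reduces them to transverse geometry (Theorem 2-5) and proves an integral formula (Proposition 2-6). These are the main new ingredients, and neither needs a smallness assumption. Section 3 solves the transverse equation up to a finite-dimensional error. Section 4 determines when that error vanishes. Section 5 gives examples.

## §1. Generalized Calabi-Yau structures with flux

### §1-1

We refer to [Hi] and [Gu] for the following facts. On a 6-manifold $M$, a section $Y+\alpha$ of $T\oplus T^*$ acts on forms by $\iota_Y+\alpha\wedge$. A nondegenerate complex pure spinor $\Phi$ defines an almost generalized complex structure $J_\Phi$. We write $J$ for the corresponding element of the spin Lie algebra, acting on forms, so that
$$[J,e\cdot{}]=(J_\Phi e)\cdot{},\qquad J\Phi=-3i\Phi .$$
If $d\Phi=0$, then $d$ is the sum of two operators that shift the eigenvalue of $J$ by $i$ and by $-i$. Hence, with $d^J=[J,d]$, the operator $dd^J$ commutes with $J$.

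Two nondegenerate pure spinors $\Phi,\Psi$ are *compatible* if $J_\Phi$ and $J_\Psi$ commute and one of $\pm J_\Phi J_\Psi$ is a generalized metric $\mathcal G$. This amounts to a Riemannian metric $g$ and a 2-form $B_g$. For a 1-form $\alpha$, the vector part of $\mathcal G\alpha$ is $g^{-1}\alpha$, and the 1-form part is the contraction of that vector with $B_g$.

For a compatible pair we use the Mukai pairing to put
$$e^{2A}=c\,\big|(\Phi,\bar\Phi)/(\Psi,\bar\Psi)\big|,\qquad F=d^J\big(e^{-2A}\operatorname{Im}\Psi\big).\tag{1-1-1}$$
The constant $c>0$ can be absorbed into $\Phi$. We fix it in Proposition 2-3.

**Definition 1-1.** A *generalized Calabi-Yau structure with flux* is a compatible pair, with $\Phi$ odd and $\Psi$ even, such that
$$d\Phi=0,\qquad d\operatorname{Re}\Psi=0,\qquad dF=0 .$$

If $A$ is constant and $F=0$, this is a generalized Calabi-Yau metrical structure as in [Go].

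Up to conventions for signs and constants, the first two equations and (1-1-1) are the supersymmetry conditions of [GMPT] in the form of [To]. The third equation is the source-free Bianchi identity. By [KT] they yield a supersymmetric solution of type IIB supergravity on $\mathbb R^{1,3}\times M$. Its string frame metric is $e^{2A}g_{1,3}+g$, its 2-form potential is $B_g$, and its $B_g$-twisted Ramond-Ramond field on $M$ is $F$. We use these facts only to interpret our results.

### §1-2

Let $S$ be a compact connected 5-manifold. Put $C=\mathbb R\times S$, and let $E$ generate the translations.

**Definition 1-2.** A *generalized Sasaki-Einstein structure* on $S$ is a generalized Calabi-Yau structure with flux on $C$ such that
$$L_E\Phi=3\Phi,\quad L_E\Psi=2\Psi,\quad \iota_EF=0,\quad \mathcal GE=\lambda\,dt,\quad e^{2A}=\lambda e^{2t}\tag{1-2-1}$$
for some function $t$ with $Et=1$ and some positive function $\lambda$ on $S$.

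The fourth condition says that $g=\lambda\,dt^2+g_S$ and $\iota_EB_g=0$. The ten-dimensional metric is therefore the warped product
$$\lambda\,(e^{2t}g_{1,3}+dt^2)+g_S$$
of $AdS_5$ and $S$. The forms $B_g$ and $F$ are pulled back from $S$.

## §2. The transverse equation

### §2-1. Poisson cones

A *Poisson cone* consists of a complex structure $I$ on $C$, a holomorphic volume form $\Omega$ with $L_E\Omega=3\Omega$, and a holomorphic function $f$ with $Ef=3f$. Put $\xi=IE$ and $\chi=\iota_E\Omega$.

A tensor is *invariant* if $E$ and $\xi$ preserve it. A form is *horizontal* if $\iota_E$ and $\iota_\xi$ annihilate it, and *basic* if it is also invariant. A *potential* is a real function $t$ with $Et=1$ and $\xi t=0$. We assume that a potential exists.

Let $\mathcal I$ act on $(p,q)$-forms as $i(q-p)$, and put $d^c=[\mathcal I,d]$. On functions, $d^ch=-dh\circ I$. With the convention $\iota_{Y\wedge Y'}=\iota_{Y'}\iota_Y$, define invariant bivectors $\Pi$ and $P$ by
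$$\Pi\in\Gamma(\wedge^2T^{1,0}),\qquad \iota_\Pi\Omega=-2i\,df,\qquad P=\Pi+\bar\Pi .$$
For a 1-form $\alpha$, define the vector field $P\alpha$ by $[\iota_P,\alpha\wedge]=\iota_{P\alpha}$. The form
$$\Phi=\Omega+df=\exp(\tfrac i2\iota_\Pi)\,\Omega$$
is a closed nondegenerate pure spinor, and $J=\mathcal I+\iota_P$. In particular
$$J_\Phi E=\xi,\qquad \nu_h:=J_\Phi\,dh=d^ch+P\,dh .$$

Given a potential $t$, we set
$$\eta=d^ct,\qquad X=P\,dt,\qquad \nu=\eta+X,\qquad v=e^{-6t}\chi\wedge\bar\chi .\tag{2-1-1}$$
Then $\eta(E)=0$, $\eta(\xi)=1$ and $\Omega=(dt+i\eta)\wedge\chi$. The form $v$ is a basic transverse volume form.

For a basic 4-form $\alpha$ we write $\int\alpha=\int_{\{t=0\}}\eta\wedge\alpha$. This depends only on $E$ and $\xi$. It vanishes when $\alpha$ is the differential of a basic form.

On horizontal even forms we use the pairing of signature $(4,4)$
$$\langle\alpha,\beta\rangle=\alpha_2\wedge\beta_2-\alpha_0\beta_4-\beta_0\alpha_4 ,$$
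where subscripts denote degrees. The operator $J$ is skew for this pairing.

If $h$ is a basic function or a potential, put
$$\mathcal L_h=d\circ\nu_h+\nu_h\circ d=dd^ch\wedge{}+L_{Pdh},\qquad \mathcal L=\mathcal L_t .$$

**Lemma 2-1.**

1. *If $\alpha$ is basic and closed with $J\alpha=0$, then $\mathcal L_h\alpha$ has the same three properties.*
2. *For basic even forms, $\langle\mathcal L_h\alpha,\beta\rangle+\langle\alpha,\mathcal L_h\beta\rangle=L_{Pdh}\langle\alpha,\beta\rangle$.*
3. *For an invariant 1-form $\alpha$, we have $L_{P\alpha}v=(6\alpha(X)-\iota_Pd\alpha)\,v$. In particular $L_Xv=0$.*

*Proof.* (1) We have $d^J(h\alpha)=\nu_h\cdot\alpha$. Hence $\mathcal L_h\alpha=dd^J(h\alpha)$, which is closed and annihilated by $J$. It is basic because $dd^ch$ is basic and $Pdh$ is invariant.

(2) Exterior multiplication by a basic 2-form is skew for the pairing.

(3) In coordinates with $\Omega=dw_1\wedge dw_2\wedge dw_3$, the coefficients of $\Pi$ satisfy $\sum_j\partial_j\Pi^{jk}=0$. Hence
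$$L_{P\alpha}(\Omega\wedge\bar\Omega)=-(\iota_Pd\alpha)\,\Omega\wedge\bar\Omega .$$
The form $v$ is a constant multiple of $\iota_\xi\iota_E(e^{-6t}\Omega\wedge\bar\Omega)$, and $dt(P\alpha)=-\alpha(X)$. The formula follows. ∎

### §2-2. The second spinor

Let $t$ be a potential and $B$ a closed real basic 2-form. We define
$$\theta=\eta+\iota_XB,\qquad \omega=\tfrac12d\theta,\qquad \mu=\omega^2/v,\tag{2-2-1}$$
$$F_1=d^c\mu+\iota_{Pd\mu}B+\iota_XL_X\omega .\tag{2-2-2}$$
The forms $\omega$ and $F_1$ and the function $\mu$ are basic.

**Definition 2-2.** The pair $(t,B)$ is *admissible* if $\mu>0$ and
$$\mathcal IB+\tfrac12\iota_P(B^2-v)=0.\tag{2-2-3}$$

For an admissible pair put
$$a=1+B+\tfrac12(B^2-v),\qquad b=\tfrac12\mathcal La,\qquad \lambda=\mu^{-1/2}.$$
Both $a$ and $b$ are basic and closed. Also $b_0=0$ and $b_2=\omega$.

Equation (2-2-3) gives $B^{0,2}=\frac i2\iota_\Pi a_4$ and $B^{2,0}=-\frac i2\iota_{\bar\Pi}a_4$. Hence $\iota_PB=0$, and so $Ja=0$. By Lemma 2-1,
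$$Ja=Jb=0,\qquad \langle a,a\rangle=v,\qquad \langle a,b\rangle=\tfrac14L_Xv=0,\qquad\langle b,b\rangle=\mu v.\tag{2-2-4}$$

**Proposition 2-3.** *For an admissible pair, the form*
$$\Psi=i\lambda^{-1}e^{2t}\exp\!\big(B-\lambda^2dt\wedge\iota_X\omega-i\lambda(\omega+dt\wedge\theta)\big)\tag{2-2-5}$$
*is a nondegenerate pure spinor. It satisfies $d\operatorname{Re}\Psi=0$, and $J_\Psi$ commutes with $J_\Phi$. If the pair $(\Phi,\Psi)$ is compatible, then (1-2-1) holds, for a universal choice of $c$, and*
$$F=\nu_\mu\cdot a+\nu\cdot\mathcal Lb .\tag{2-2-6}$$
*The part of $F$ of degree one is (2-2-2).*

*Proof.* Nondegeneracy follows from $(\omega+dt\wedge\theta)^3=3\,dt\wedge\eta\wedge\omega^2$.

By (2-2-4), the form $a-i\lambda b$ is null for the pairing, so it equals $\exp(B-i\lambda\omega)$. Hence
$$\Psi=i\lambda^{-1}e^{2t}(1-i\lambda\,dt\cdot\nu)\cdot(a-i\lambda b).$$
Its real and imaginary parts are
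$$\operatorname{Re}\Psi=e^{2t}(b+dt\cdot\nu\cdot a)=\tfrac12d(e^{2t}\nu\cdot a),$$
$$\operatorname{Im}\Psi=\lambda e^{2t}\tau,\qquad \tau=\mu a-dt\cdot\nu\cdot b .$$

Both $dt$ and $\nu=J_\Phi dt$ are isotropic, so $[J,dt\cdot\nu]=\nu\cdot\nu-dt\cdot dt=0$. Thus $J\Psi=0$. It follows that $J_\Phi$ preserves the annihilator of $\Psi$, and so commutes with $J_\Psi$.

Up to universal constants,
$$(\Phi,\bar\Phi)=e^{6t}\,dt\wedge\eta\wedge v,\qquad (\Psi,\bar\Psi)=\lambda e^{4t}\,dt\wedge\eta\wedge\omega^2 .$$
So we can choose $c$ to make $e^{2A}=\lambda e^{2t}$. Then, using $J\tau=Ja=J\mathcal Lb=0$,
$$F=J\,d\tau=J(d\mu\wedge a+dt\wedge\mathcal Lb)=\nu_\mu\cdot a+\nu\cdot\mathcal Lb .$$
This form is annihilated by $\iota_E$, and its part of degree one is (2-2-2).

Finally, (2-2-5) gives $L_E\Psi=2\Psi$ and $(\xi-i\lambda\,dt)\cdot\Psi=0$. Hence $J_\Psi J_\Phi E=J_\Psi\xi=\pm\lambda\,dt$. Positivity of $\mathcal G$ gives $\mathcal GE=\lambda\,dt$. ∎

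### §2-3. The Bianchi identity

**Lemma 2-4.** *For an admissible pair, the form (2-2-6) satisfies*
$$dF=dF_1+B\wedge dF_1,\qquad \mathcal I\,dF_1+\iota_P(B\wedge dF_1)=0 .$$

*Proof.* The form $dF=\mathcal L_\mu a+\mathcal L^2b$ is basic and has no part of degree zero. From Lemma 2-1 and (2-2-4) we obtain
$$\langle\mathcal L_\mu a,a\rangle=\tfrac12L_{Pd\mu}v=3(X\mu)v,$$
$$\langle\mathcal Lb,a\rangle=-2\mu v,\qquad \langle\mathcal Lb,b\rangle=\tfrac12(X\mu)v,$$
$$\langle\mathcal L^2b,a\rangle=L_X\langle\mathcal Lb,a\rangle-2\langle\mathcal Lb,b\rangle=-3(X\mu)v .$$
Thus $\langle dF,a\rangle=0$, which is the first assertion. The second is the part of degree two of $J\,dF=dd^JJ\tau=0$. ∎

**Theorem 2-5.** *Let $(t,B)$ be admissible, and suppose that $(\Phi,\Psi)$ is compatible. Then $(\Phi,\Psi)$ is a generalized Sasaki-Einstein structure if and only if*
$$\omega\wedge d\big(d^c\mu+\iota_{Pd\mu}B+\iota_XL_X\omega\big)=0.\tag{2-3-1}$$

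*Proof.* By Proposition 2-3 we need only show that (2-3-1) implies $dF=0$.

The horizontal form $\varphi=\iota_E\Phi=3f+\chi$ satisfies
$$J\varphi=-2i\varphi,\qquad \langle\varphi,\varphi\rangle=0,\qquad\langle\varphi,\bar\varphi\rangle>0 .$$
It is therefore orthogonal to $a$, $b$ and $dF$, all of which lie in the kernel of $J$. By (2-2-4), the forms $a,b,\operatorname{Re}\varphi,\operatorname{Im}\varphi$ span a positive 4-plane at each point.

By Lemma 2-4 and (2-3-1), the form $dF$ lies in the orthogonal complement of this plane, which is negative definite. But $\int\langle dF,dF\rangle=\int dF_1\wedge dF_1=0$. Hence $dF=0$. ∎

When $f=0$, equation (2-3-1) says that $\mu$ is constant. This is the transverse Kähler-Einstein equation.

### §2-4. An integral formula

**Proposition 2-6.** *Let $Y$ be an invariant real vector field, and put $\kappa_Y=(L_Y\chi\wedge\bar\chi)/(\chi\wedge\bar\chi)$. Then*
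$$\int F_1(Y)\,v=\int\big(6\,\theta(Y)-2\operatorname{Im}\kappa_Y+\iota_PL_YB\big)\,\omega^2+\int\omega(X,L_YX)\,v .$$

*Proof.* We treat the three terms of (2-2-2) in turn.

First, $L_{IY}\Omega=d\iota_{IY}\Omega=iL_Y\Omega$. Since $L_Y(dt+i\eta)$ is basic, we have $L_Y\Omega\wedge\bar\Omega=\kappa_Y\,\Omega\wedge\bar\Omega$. Hence $L_{IY}v=(6\eta(Y)-2\operatorname{Im}\kappa_Y)v$, and
$$\int d^c\mu(Y)\,v=\int\mu\,L_{IY}v=\int(6\eta(Y)-2\operatorname{Im}\kappa_Y)\,\omega^2 .$$

Next, put $\alpha=\iota_YB$, so that $d\alpha=L_YB$ and $B(Pd\mu,Y)=d\mu(P\alpha)$. Lemma 2-1 (3) gives
$$\int B(Pd\mu,Y)\,v=-\int\mu\,L_{P\alpha}v=\int\big(6B(X,Y)+\iota_PL_YB\big)\,\omega^2 .$$

Finally, $(L_X\omega)(X,Y)=X(\omega(X,Y))+\omega(X,L_YX)$. The first summand integrates to zero because $L_Xv=0$. ∎

## §3. Deformations of Sasaki-Einstein structures

### §3-1. The parameter space

From now on $S$ is Sasaki-Einstein, and its cone $(C,I_0)$ has a parallel holomorphic volume form $\Omega_0$. Such a form exists, for example, when $S$ is simply connected. Let $r$ be the radius, $E=r\partial_r$ and $t_0=\log r$.

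The transverse Kähler form $\omega_0=\frac12d\eta_0$ has Ricci form $6\omega_0$. We scale $\Omega_0$ so that $e^{-6t_0}\chi_0\wedge\bar\chi_0=\omega_0^2$. For $f=0$ the pair $(t_0,0)$ is admissible with $\mu=1$. It gives the compatible pair
$$\Phi=\Omega_0,\qquad \Psi=ir^2\exp\big(-i(\omega_0+dt_0\wedge\eta_0)\big),$$
with $F=2\eta_0\wedge\omega_0^2$.

Hodge theory, elliptic estimates and the Kähler identities hold for basic forms, whether or not the Reeb orbits are closed [EK]. We use the following standard facts.

**(a)** By the Bochner formula, there are no nonzero basic harmonic 1-forms or $(2,0)$-forms. The group $H^2(S,\mathbb R)$ is the space of real basic harmonic primitive $(1,1)$-forms.

**(b)** Let $\Delta$ be the Laplacian on basic functions, with nonpositive spectrum, and put $\mathfrak h=\ker(\Delta+12)$. Then $Y\mapsto\eta_0(Y)$ is an isomorphism from the Lie algebra $\mathfrak k$ of $K$ onto $\mathfrak h$. This is the transverse Matsushima theorem (see [FOW]). In particular $\int\eta_0(Y)\,\omega_0^2=0$ for $Y\in\mathfrak k$.

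We say that a horizontal form has *weight 3* if $L_E$ and $L_\xi$ act on it by $3$ and $3i$. These are the basic forms with values in the transverse anticanonical bundle $\mathcal K^{-1}$. Contraction with $\chi_0$ identifies the transverse holomorphic tangent bundle $T$ with $\wedge^{1,0}\otimes\mathcal K^{-1}$. Define
$$\mathcal T=\{\bar\partial\text{-harmonic }(1,1)\text{-forms of weight }3\}\cong H^1_B(T),$$
$$\mathcal F=\{\text{holomorphic functions of weight }3\},\qquad V=\mathcal T\oplus\mathcal F .$$

The Akizuki-Nakano identity gives $H^2_B(T)=0$ and $H^1_B(\mathcal K^{-1})=0$. It also shows that the $\partial$- and $\bar\partial$-Laplacians agree on $(1,1)$-forms of weight 3. So every $z\in\mathcal T$ is closed and coclosed for the Chern connection. In particular
$$dz=3(dt_0+i\eta_0)\wedge z.\tag{3-1-1}$$
By the Kähler identities the trace of $z$ is a parallel section of $\mathcal K^{-1}$, hence zero. Thus $z$ is primitive.

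**Lemma 3-1.** *For small $x=(z,f)\in V$ there is a real-analytic $K$-equivariant family of Poisson cones $(I_z,\Omega_z,f_z)$ with the following properties.*

1. *$I_zE=\xi$. The function $f_z$ is linear in $f$, and $f_0=f$.*
2. *$\chi_z=\chi_0+z+O(|z|^2)$, and the part of $\chi_z$ of type $(2,0)$ for $I_0$ is $\chi_0$.*
3. *$d^c_zt_0=\eta_0+O(|z|^2)$.*

*Proof.* Since $H^2_B(T)=0$, Kuranishi's construction with the basic Green operator [EN] gives integrable basic Beltrami differentials $\epsilon(z)$. They depend holomorphically and equivariantly on $z$, and their linear term corresponds to $z$. Put $\chi_z=\exp(\epsilon(z)\lrcorner)\chi_0$. This form is decomposable, has weight 3, and satisfies (2).

Integrability gives $d\chi_z=3\alpha_z\wedge\chi_z$ for some 1-form $\alpha_z$. The weight forces $\alpha_z(E)=1$ and $\alpha_z(\xi)=i$. Thus $\Omega_z=\frac13d\chi_z$ is closed and decomposable. It defines a complex structure $I_z$ with $I_zE=\xi$, and
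$$\Omega_z=(dt_0+i\,d^c_zt_0)\wedge\chi_z .$$
Comparison with (3-1-1) gives (3).

Since $H^1_B(\mathcal K^{-1})=0$, the $I_z$-holomorphic functions of weight 3 form a vector bundle near $z=0$. We take for $f_z$ the one whose orthogonal projection to $\mathcal F$ is $f$. ∎

We equip $V$ with a particular $K$-invariant Hermitian product. For $f\in\mathcal F$, form $\Pi$ and $X$ using $I_0$ and $t_0$. At a point, choose transverse coordinates with $\omega_0=\frac i2\sum dw_j\wedge d\bar w_j$. Write the transverse parts of $\Pi$ and $X$ as $\sigma\,\partial_1\wedge\partial_2$ and $\sum(X^j\partial_j+\bar X^j\bar\partial_j)$.

Both $\sigma$ and $X^j$ are complex linear in $f$. Since $\iota_\Pi\chi_0=-6if$, the coefficient $\sigma$ vanishes only where $f$ does. Put
$$\langle x,x'\rangle_V=\int\Big(-2\,\frac{z\wedge\bar z'}{\chi_0\wedge\bar\chi_0}+\frac14\sigma\bar\sigma'+\sum_jX^j\bar X'^j\Big)\,\omega_0^2 .\tag{3-1-2}$$
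This is positive definite, because primitive $(1,1)$-forms are anti-self-dual.

**Theorem 3-2.** *There are $\delta>0$ and a real-analytic, $K$-equivariant family of smooth compatible pairs $(\Phi_x,\Psi_{x,B_0})$, for $x\in V$ and $B_0\in H^2(S,\mathbb R)$ of norm less than $\delta$, which is the Sasaki-Einstein structure at the origin. Here $\Phi_x=\Omega_z+df_z$. Fix $B_0$, and let $Z$ be the set of $x$ for which the pair is a generalized Sasaki-Einstein structure. Then:*

1. *Every closed $G$-orbit in $V$ that meets $\{|x|<\delta/2\}$ meets $Z$ in exactly one $K$-orbit.*
2. *No non-closed $G$-orbit meets $Z$.*
3. *The number $\int_SF_5$ is constant on $Z$, and $F_3\neq0$ wherever $f_z\ne0$.*

Analyticity is meant in the $C^{2,\alpha}$ norm on $S$. We construct the family now and prove (1)–(3) in §4-3.

### §3-2. Construction of the family

We write $p=(x,B_0)$.

**Proposition 3-3.** *For small $p$ there is a smooth admissible pair $(t_0+u,B)$ on the Poisson cone $(I_z,\Omega_z,f_z)$ such that*
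$$\omega\wedge dF_1\in\mathfrak h\cdot\omega_0^2.\tag{3-2-1}$$
*The pair $(u,B)$ is a real-analytic, $K$-equivariant function of $p$ with values in $C^{4,\alpha}$, and it vanishes at $p=0$. Moreover $u$, $\theta-\eta_0$ and $F_1$ are $O(|p|^2)$.*

*Proof.* Let $\mathcal B$ be the space of real basic $C^{4,\alpha}$ forms of type $(2,0)+(0,2)$ for $I_0$, and let $\mathrm{pr}$ be the projection onto this type. By (a), each $\beta\in\mathcal B$ is the self-dual part of a unique exact basic form $R\beta$. The operator $R$ is bounded in $C^{4,\alpha}$.

Let $\mathcal U^k$ be the space of basic $C^{k,\alpha}$ functions orthogonal to the constants and to $\mathfrak h$. Let $\pi$ be the orthogonal projection onto $\mathfrak h^\perp$.

For $(\beta,u)\in\mathcal B\times\mathcal U^4$ put $B=B_0+R\beta$ and $t=t_0+u$. Define $v,\omega,\mu,F_1$ by (2-1-1), (2-2-1) and (2-2-2), and consider
$$\mathcal N(p,\beta,u)=\Big(\mathrm{pr}\big(\mathcal IB+\tfrac12\iota_P(B^2-v)\big),\ \ \pi\big(\omega\wedge dF_1/\omega_0^2\big)\Big).$$
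The second component involves at most four derivatives of $u$ and three of $B$. It has mean zero by Stokes' theorem. So $\mathcal N$ is a real-analytic equivariant map into $\mathcal B\times\mathcal U^0$, and it vanishes at the origin.

At $p=0$ we have $P=0$ and $F_1=d^c\mu$, with
$$\mu=e^{6u}(\omega_0+\tfrac12dd^cu)^2/\omega_0^2 .$$
Since $\omega_0\wedge dd^cu=\frac12(\Delta u)\,\omega_0^2$, the derivative of $\mathcal N$ in $(\beta,u)$ at the origin is
$$(\beta,u)\longmapsto\big(\mathcal I_0\beta,\ \tfrac14\Delta(\Delta+12)u\big).$$
This is an isomorphism. The implicit function theorem gives a locally unique solution of $\mathcal N=0$, which is analytic and equivariant in $p$.

For small $z$, the projection $\mathrm{pr}$ is injective on forms of type $(2,0)+(0,2)$ for $I_z$. Hence (2-2-3) holds. Since $\mu$ is close to 1, the pair is admissible.

We next estimate $u$. The form $B$ enters $F_1$ only in products with $P$. By Lemma 3-1, the second component of $\mathcal N(p,\beta,0)$ therefore vanishes to second order in $(p,\beta)$. This gives $u=O(|p|^2)$. The estimates for $\theta-\eta_0$ and $F_1$ follow from their definitions.

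For regularity, write $R\beta=d\gamma$ with $d^*\gamma=0$. Together with $\omega_0\wedge d\gamma=0$ and the first equation of $\mathcal N=0$, this is a first-order elliptic system for $\gamma$. It contains $u$ without derivatives. So $u\in C^{k,\alpha}$ implies $B\in C^{k,\alpha}$.

Equation (3-2-1) is a quasilinear fourth-order equation for $u$, with principal part close to $\frac14\Delta^2$ and smooth right side. So $u,B\in C^{k,\alpha}$ with $k\ge4$ implies $u\in C^{k+1,\alpha}$. By induction both are smooth. ∎

We define $\Psi_p$ by (2-2-5). The structures $J_\Phi$ and $J_\Psi$ commute by Proposition 2-3. Their product is definite at $p=0$. It remains definite for small $p$, because it is invariant under $E$ and $S$ is compact. Thus $(\Phi_x,\Psi_p)$ satisfies every condition of Definition 1-2 except possibly $dF=0$.

## §4. The obstruction

### §4-1. The obstruction map

Using (a) and the fixed transverse metric, write
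$$F_1=dh+F',\qquad d^*F'=0,\qquad \int h\,\omega_0^2=0 .$$
Define $\mathfrak m_p\in\mathfrak k^*$ by
$$\mathfrak m_p(Y)=\int F'(Y)\,v .$$

**Lemma 4-1.** *For small $p$, we have $dF=0$ if and only if $\mathfrak m_p=0$.*

*Proof.* If $dF=0$, then $F'$ is harmonic, and so it is zero.

For the converse, consider the following linear operator on real coclosed basic 1-forms of class $W^{1,2}$, with values in $L^2\oplus L^2\oplus\mathfrak k^*$:
$$D_p\gamma=\Big(\mathcal I\,d\gamma+\iota_P(B\wedge d\gamma),\ \ \pi(\omega\wedge d\gamma/\omega_0^2),\ \ Y\mapsto\int\gamma(Y)\,v\Big).$$

We claim that $D_0$ is injective. Suppose $D_0\gamma=0$. Then $d\gamma$ has type $(1,1)$, and $\omega_0\wedge d\gamma=k\,\omega_0^2$ with $k\in\mathfrak h$. By (b), $k=\eta_0(Y)$ for some $Y\in\mathfrak k$, and then $dk=-2\iota_Y\omega_0$. Hence
$$\int k^2\omega_0^2=-\int dk\wedge\gamma\wedge\omega_0=-\int\gamma(Y)\,\omega_0^2=0 .$$
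So $d\gamma$ is exact and anti-self-dual, and therefore zero. Then $\gamma=0$ by (a).

The elliptic estimate for $d^++d^*$ and Rellich's lemma now give $\|\gamma\|_{W^{1,2}}\le c_1\|D_0\gamma\|$. Since $D_p\to D_0$ in operator norm, $D_p$ is injective for small $p$.

If $\mathfrak m_p=0$, then $D_pF'=0$ by Lemma 2-4 and (3-2-1). Thus $F'=0$, and $dF=0$ by Lemma 2-4. ∎

The next proposition gives the leading term of $\mathfrak m_p$. It also shows that $\mathfrak m_p(Y)$ depends on $Y$ only through the vector $L_Yx\in V$, which is what controls the higher terms.

**Proposition 4-2.** *There is a smooth $K$-equivariant map $\Theta$ with values in $V$ such that*
$$\mathfrak m_p(Y)=\operatorname{Im}\langle L_Yx,\Theta(p)\rangle_V,\qquad \Theta(p)=x+O(|p|^2).$$

*Proof.* For $\dot x\in V$, let a dot denote the derivative of our family at $p$ in the direction $\dot x$. The group $K$ is connected, so it fixes $B_0$. By equivariance, when $\dot x=L_Yx$ the dot coincides with $L_Y$ on every tensor of the family.

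Put $\zeta=\theta-\eta_0$, a basic 1-form. Let $\theta_s=\eta_0+s\zeta$ and $\omega_s=\frac12d\theta_s$. For $Y\in\mathfrak k$ we have $d(\theta_s(Y))=sL_Y\zeta-2\iota_Y\omega_s$. Integration by parts gives
$$\frac d{ds}\int\theta_s(Y)\,\omega_s^2=\int\big(\zeta(Y)\,\omega_s^2+\theta_s(Y)\,d\zeta\wedge\omega_s\big)=-s\int L_Y\zeta\wedge\zeta\wedge\omega_s .$$
At $s=0$ the integral $\int\theta_s(Y)\,\omega_s^2$ vanishes by (b). Also $\int(Yh)\,v=-\int h\,L_Yv$.

Proposition 2-6 therefore gives $\mathfrak m_p(Y)=\ell_p(L_Yx)$, where $\ell_p$ is the real linear form on $V$ defined by
$$\begin{aligned}\ell_p(\dot x)={}&\int\Big(-2\operatorname{Im}\frac{\dot\chi\wedge\bar\chi}{\chi\wedge\bar\chi}+\iota_P\dot B\Big)\,\omega^2+\int\omega(X,\dot X)\,v\\&+\int h\,\dot v-6\int_0^1s\Big(\int\dot\zeta\wedge\zeta\wedge\omega_s\Big)ds .\end{aligned}$$
It is smooth and equivariant in $p$. Define $\Theta$ by $\ell_p(\dot x)=\operatorname{Im}\langle\dot x,\Theta(p)\rangle_V$.

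It remains to compute $\ell_p$ modulo $O(|p|^2|\dot x|)$. The second line is negligible, since $h$ and $\zeta$ are $O(|p|^2)$. In the first line, Lemma 3-1 (2) gives $\dot\chi\wedge\bar\chi\equiv\dot z\wedge\bar z$.

In the coordinates used for (3-1-2), we have $\omega_0^2=\frac12dw_1\wedge dw_2\wedge d\bar w_1\wedge d\bar w_2$. So (2-2-3) gives
$$B^{2,0}=\tfrac i8\,\bar\sigma\,dw_1\wedge dw_2+O(|p|^2).$$
Therefore
$$\iota_P\dot B\equiv2\operatorname{Re}\big(\tfrac i8\sigma\bar{\dot\sigma}\big)=\tfrac14\operatorname{Im}(\dot\sigma\bar\sigma),\qquad \omega(X,\dot X)\equiv\operatorname{Im}\sum_j\dot X^j\bar X^j .$$
Adding the three terms, we find $\ell_p(\dot x)\equiv\operatorname{Im}\langle\dot x,x\rangle_V$. ∎

### §4-2. A perturbed Kempf-Ness theorem

Let a compact connected group $K$ act unitarily on $V$, and let $G$ be its complexification. Write $x\cdot y=\operatorname{Re}\langle x,y\rangle_V$. Elements of $i\mathfrak k$ act as Hermitian operators.

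We use two standard facts of geometric invariant theory [KN], [MFK].

- A point $x_0$ of minimal norm in a closed orbit satisfies $Nx_0\cdot x_0=0$ for all $N\in i\mathfrak k$. Its stabilizer in $\mathfrak k\otimes\mathbb C$ is the complexification of its stabilizer in $\mathfrak k$.
- If the orbit of $x$ is not closed, there is $N\in i\mathfrak k$ with $Nx\neq0$ such that $e^{sN}x$ converges as $s\to-\infty$.

**Lemma 4-3.** *Let $\Theta:\{|x|<\delta\}\to V$ be smooth and $K$-equivariant, with $\|D\Theta-1\|\le\frac12$. Put*
$$m_N(x)=Nx\cdot\Theta(x),\qquad Z=\{x: m_N(x)=0\text{ for all }N\in i\mathfrak k\}.$$
*Then $Z$ satisfies (1) and (2) of Theorem 3-2.*

*Proof.* The vector $\Theta(0)$ is fixed by $K$. Subtracting it does not change $m_N$, so we assume $\Theta(0)=0$.

Equivariance gives $N\Theta(x)=iD\Theta(-iNx)$. Hence
$$dm_N(w)=q_x(w,Nx),\qquad q_x(w,w'):=w\cdot iD\Theta(-iw')+w'\cdot D\Theta(w).$$
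The bound on $D\Theta$ gives $q_x(w,w)\ge|w|^2$. Thus, if $Nx\neq0$, the function $s\mapsto m_N(e^{sN}x)$ is strictly increasing while the path stays in the ball.

Suppose that $x\in Z$ has a non-closed orbit, and take $N$ as in the second fact above. For $s\le0$ the path $e^{sN}x$ has norm at most $|x|$. Its limit is annihilated by $N$. So $m_N$ vanishes at both ends, a contradiction. This proves (2).

Suppose that $x$ and $e^Nx$ both lie in $Z$. The path between them stays in the ball, because $|e^{sN}x|^2$ is convex in $s$. Hence $Nx=0$. Since $G=K\exp(i\mathfrak k)$, this proves the uniqueness in (1).

For existence, let $x_0$ have minimal norm in a closed orbit $O$, with $|x_0|<\delta/2$. Let $\mathfrak l\subset\mathfrak k$ be its stabilizer. The set $U$ of points of the ball whose stabilizer in $\mathfrak k$ equals $\mathfrak l$ is open in the fixed subspace $V^{\mathfrak l}$.

Put $\Theta^s(x)=x+s(\Theta(x)-x)$ for $0\le s\le1$, and define $m^s_N$ and $q^s$ accordingly. For $x\in U$ there is a unique $w_s(x)\in i\mathfrak k\,x$ such that
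$$q^s_x(w_s,w')=-w'\cdot(\Theta(x)-x)\qquad\text{for all }w'\in i\mathfrak k\,x .$$
It depends smoothly on $(s,x)$ and satisfies $|w_s|\le\frac12|x|$. By uniqueness it lies in $V^{\mathfrak l}$.

Let $x_s$ be the integral curve of $w_s$ starting at $x_0$. It stays in $O$ and satisfies $|x_s|\le e^{1/2}|x_0|<\delta$. By the choice of $w_s$, the function $m^s_N(x_s)$ is constant, and so it is zero.

Suppose that the curve is defined on $[0,s_*)$. It then has a limit $x_*\in O\cap V^{\mathfrak l}$. The stabilizer of $x_*$ in $\mathfrak k$ contains $\mathfrak l$. Its dimension is at most the complex dimension of the stabilizer of $x_*$ in $G$, which equals $\dim\mathfrak l$. Hence $x_*\in U$. So the curve extends to $[0,1]$, and $x_1\in O\cap Z$. ∎

### §4-3. Proof of Theorem 3-2

Take the family of §3-2. By Lemma 4-1 and Proposition 4-2, a point $x$ lies in $Z$ exactly when
$$Nx\cdot\Theta(x,B_0)=0\qquad\text{for all }N\in i\mathfrak k .$$
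Choose $\delta$ so that $\|D_x\Theta-1\|\le\frac12$ for $|x|,|B_0|<\delta$. Lemma 4-3 gives (1) and (2).

By (2-2-6) we have $F_5=\eta\wedge(\mathcal Lb)_4$, where $(\mathcal Lb)_4=d\eta\wedge\omega+L_Xb_4$. Hence $\int_SF_5=2\int\omega_0^2$ for every $p$.

Also $\iota_\xi F_3=(\mathcal Lb)_2$. The identity $J\mathcal Lb=0$ gives
$$\mathcal I\,\iota_\xi F_3=-\iota_P(\mathcal Lb)_4 .$$
For small $\delta$ the form $(\mathcal Lb)_4$ is close to $2\omega_0^2$. So the right side vanishes only where the transverse part of $P$ does, that is, where $f_z=0$. This proves (3). ∎

## §5. Examples

### §5-1. The sphere

For $S=S^5$ the transverse geometry is $\mathbb{CP}^2$. Here $\mathcal T=0$, $H^2(S,\mathbb R)=0$ and $K=SU(3)$. The space $V$ consists of the cubic forms on $\mathbb C^3$.

The nonzero closed $SL_3(\mathbb C)$-orbits are those of the smooth cubics and the triangles, and $V/\!/G\cong\mathbb C^2$. So Theorem 3-2 gives a family of solutions with two complex parameters. In this case we can name the points of $Z$.

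**Theorem 5-1.** *For all sufficiently small $(\alpha,\beta)\in\mathbb C^2$ there is a smooth generalized Sasaki-Einstein structure on $S^5$ whose closed pure spinor is*
$$dw_1\wedge dw_2\wedge dw_3+d\big(\alpha\,w_1w_2w_3+\beta(w_1^3+w_2^3+w_3^3)\big).$$
*It depends real-analytically on $(\alpha,\beta)$, and its 3-form flux is nonzero unless $\alpha=\beta=0$.*

*Proof.* Let $\Gamma\subset SU(3)$ be generated by the cyclic permutation of the coordinates and by $\operatorname{diag}(1,e^{2\pi i/3},e^{4\pi i/3})$. It fixes these cubic forms. By equivariance it also fixes the obstruction $\mathfrak m_p\in\mathfrak{su}(3)^*$.

The group $\Gamma$ acts irreducibly on $\mathbb C^3$, so by Schur's lemma it fixes no nonzero element of $\mathfrak{su}(3)^*$. Hence $\mathfrak m_p=0$. Now apply Lemma 4-1 and Theorem 3-2. The constant used to normalize $\Omega_0$ is removed by multiplying both spinors by the same positive number. ∎

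### §5-2. Other Sasaki-Einstein manifolds

For the link $T^{1,1}$ of the conifold, the transverse geometry is $\mathbb{CP}^1\times\mathbb{CP}^1$. The space $V=H^0(\mathcal O(2,2))$ is the space of $3\times3$ matrices, on which $G$ acts through $SO_3(\mathbb C)\times SO_3(\mathbb C)$. Thus $V/\!/G\cong\mathbb C^3$. For each small $B_0\in H^2(S,\mathbb R)\cong\mathbb R$ we obtain a family with three complex parameters.

Now let $S$ be the canonical circle bundle of a Kähler-Einstein del Pezzo surface obtained by blowing up $k$ points of $\mathbb{CP}^2$, with $4\le k\le8$. The group $K$ is trivial, and
$$\dim_{\mathbb C}V=(2k-8)+(10-k)=k+2,\qquad b_2(S)=k .$$
Every small $(z,f,B_0)$ then gives a generalized Sasaki-Einstein structure.

The dimension counts in [Ko] and [GKSTW] also include the constant part of the dilaton and the periods of the Ramond-Ramond potentials. These correspond to a constant rescaling of the spinors and to a choice of potentials for $F_1$ and $F_3$, and they impose no further equations.
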